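# The covariance of almost-primes in $\mathbb F_q[T]$ over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rodgers computed the covariance of almost-primes in short intervals of $\mathbb F_q[T]$ in the limit $q\to\infty$. We prove an asymptotic formula for fixed $q$, with all lower-order terms and a power-saving error. It holds for intervals of every length up to $X^{1-\varepsilon}$, where $X=q^n$, provided $q\ge q_0(\varepsilon)$ and the characteristic is at least $7$.

## 1. Introduction

Let $q$ be a power of a prime $p$, and let $\mathcal M_n$ be the set of monic polynomials of degree $n$ in $\mathbb F_q[T]$. Put
$$\Lambda_j(f)=\sum_{d\mid f}\mu(d)\deg(f/d)^j,\qquad \widetilde\Psi_j(f;h)=\sum_{\deg(g-f)\le h}\bigl(\Lambda_j(g)-n^j+(n-1)^j\bigr)$$
for $f\in\mathcal M_n$, with divisors monic. Define
$$\operatorname{Cov}_{j,k}(n,h)=q^{-n-h-1}\sum_{f\in\mathcal M_n}\widetilde\Psi_j(f;h)\widetilde\Psi_k(f;h).$$

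### Previous results

For fixed $0\le h\le n-4$, Rodgers [R1] proved
$$\lim_{q\to\infty}\operatorname{Cov}_{j,k}(n,h)=\sum_{d=1}^{n-h-2}(d^j-(d-1)^j)(d^k-(d-1)^k).\tag{1}$$
The case $j=k=1$ is due to Keating and Rudnick [KR], and both proofs use Katz's equidistribution theorem [K1]. Rodgers [R2] later treated general factorization functions, and Hast and Matei [HM] bounded higher moments. In these works $n$ is fixed. The closer analogue of the conjectures of Goldston–Montgomery [GM] and Rodgers [R1] over $\mathbb Z$ has $q$ fixed and $n\to\infty$.

For fixed $q$, Sawin [S] bounded sums over individual short intervals, and Sawin and Shusterman [SS] proved the prime pair conjecture for suitable $q$. Gou, Wang and Xu [GWX, Theorem 1.6] recently proved the prime pair asymptotic for all odd $q>10^{200}$, with error $O_q(q^{23n/24})$ uniformly in the shift. Summing over shifts evaluates $\operatorname{Cov}_{1,1}(n,h)$ for $h\le(\frac1{24}-\varepsilon)n$. This is the widest range I know of. Even a square-root error for each shift would give only $h<n/2$.

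### New results

Define $E_{s,t,v}$ by the following product over monic primes:
$$E(\alpha,\beta,\gamma)=\prod_P\Bigl(1-\frac{\alpha^{\deg P}+\beta^{\deg P}-\gamma^{\deg P}}{q^{\deg P}}\Bigr)=\sum_{s,t,v\ge0}E_{s,t,v}\alpha^s\beta^t\gamma^v .$$
Put
$$w_{j,k}(d,v)=\sum_{s+t\le d}E_{s,t,v}(d-t)^j(d-s)^k .$$

**Theorem 1.** There is an absolute constant $C$ such that, for $p\ge7$, $j,k\ge1$ and $0\le h\le n-2$,
$$\operatorname{Cov}_{j,k}(n,h)=\sum_{d=1}^{n-h-2}(1-q^{d+h+1-n})\,w_{j,k}(d,n-d)+O_{j,k}\bigl(C^nq^{2-(n-h)/2000}\bigr).$$

As $q\to\infty$, the main term tends termwise to (1).

**Corollary 2.** Let $0<\varepsilon<1$, and fix $q\ge(2C)^{2000/\varepsilon}$ of characteristic at least $7$. Uniformly for $0\le h\le(1-\varepsilon)n$,
$$\operatorname{Cov}_{j,k}(n,h)=\frac{jk}{j+k-1}(n-h)^{j+k-1}+O_{j,k,q}\bigl((n-h)^{j+k-2}\bigr),$$
$$\operatorname{Cov}_{1,1}(n,h)=n-h-2-\frac1{q-1}+O_q\bigl(q^{-h/3}+2^{-(n-h)/2}\bigr).$$
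Moreover, let $\Theta_\chi$ be the unitarized Frobenius of a primitive even character modulo $T^{N+2}$. For $1\le n\le N/\varepsilon$, the average of $|\operatorname{Tr}\Theta_\chi^n|^2$ is $\min(n,N)+O_q(1)$.

These are fixed-field forms of Rodgers's conjecture, of the Montgomery–Soundararajan refinement [MS] of the Goldston–Montgomery conjecture, and of Montgomery's pair correlation conjecture. The lower bound on $q$ depends on $\varepsilon$, and characteristics $2,3,5$ are not covered. Theorem 1 gives no information when $n-h\le4000$.

### The geometric theorem

We work over $\overline{\mathbb F}_p$, with $p\ge7$, until §7. Let $n_1,n_2\ge0$ and $\nu=n_1+n_2$. On $X=\mathbb G_m^{n_1}\times\mathbb G_m^{n_2}$ put
$$S_i(x,y)=\sum_a x_a^i-\sum_b y_b^i\quad(i\in\mathbb Z),\qquad D=\{S_i=0\text{ for all }i\}.$$
Thus $D$ is the locus where $\prod(z-x_a)/\prod(z-y_b)$ is a $p$-th power. By Vandermonde, it is cut out by any $\nu$ consecutive $S_i$.

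Let $G$ be the group of series $1+c_1u+\dots+c_mu^m$ modulo $u^{m+1}$. Put
$$g(x,y)=\prod(1-x_au)\Big/\prod(1-y_bu)\in G,\qquad V=\{g=1\}\subset X.$$

For partitions $\lambda$ of $n_1$ and $\rho$ of $n_2$, the superscript $\lambda,\rho$ denotes the multiplicity space for the action of $\mathfrak S_{n_1}\times\mathfrak S_{n_2}$. Call $(\lambda,\rho)$ *admissible* if both are hooks, possibly empty, and their first rows satisfy $\lambda_1+\rho_1\le m+2$.

**Theorem 3.** Let $m\ge1000$ and $e=\lfloor m/1000\rfloor$. If $(\lambda,\rho)$ is admissible, then
$$H^i_c(V\setminus D,\overline{\mathbb Q}_\ell)^{\lambda,\rho}=0\qquad(i>\nu+2-e).$$

To prove this, we detect the equations $S_i=0$ with the phase $\sum P(x_a)-\sum P(y_b)$ and let the polynomial $P$ tend to infinity. The nearby cycles factor over the critical points of $P$. After a suitable filtration, many clusters of critical points each raise the cohomological degree by one, and a Hartogs-type lemma spreads this gain.

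The use of singular loci and vanishing cycles for short intervals goes back to [HM, S]. The idea of adding up small local vanishing statements is suggested by work on homological vanishing for braid groups [ES, Ma] and on factorizable perverse sheaves [KS].

## 2. Tools

Coefficients are $\overline{\mathbb Q}_\ell$, and Tate twists are omitted. We pass freely to perfections, which does not change étale sheaves. We write $K\ge a$ if the cohomology sheaves of $K$ vanish in degrees below $a$. The Artin–Schreier sheaf $\mathcal L(f)$ is attached to a fixed nontrivial character of $\mathbb F_p$, so $\mathcal L(f^p)\cong\mathcal L(f)$. We use the following known facts.

**(T1) Perverse sheaves** [BBD, §4.1]. For $f$ affine, $Rf_!$ is left t-exact. For an open immersion $j$, $Rj_*$ is left t-exact, and both $j_!$ and $Rj_*$ are t-exact if $j$ is affine. Restriction to a locus locally defined by $c$ equations sends ${}^pD^{\ge a}$ to ${}^pD^{\ge a-c}$. If $K\in{}^pD^{\ge a}$ has support of dimension at most $b$, then $K\ge a-b$.

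**(T2) Nearby cycles** [Il, §4], [La]. The functor $\Psi$ at $\tau=0$ is t-exact. It commutes with smooth pullback, proper pushforward and exterior products. We have $i^*Rj_*=R\Gamma(I,\Psi)$, where $I$ is the inertia group. Also $\Psi\mathcal L(t/\tau)=0$. The stalk of $\Psi\mathcal L((c+t^2)/\tau)$ at $t=0$ is a line in degree $1$, on which $I$ acts through $\mathcal L(c/\tau)$ times a quadratic character.

**(T3) Contraction** (see [Br]). Let $\mathbb G_m$ act on $\mathbb A^M$ with positive weights, and let $K$ be equivariant up to a Kummer sheaf of finite order. Then $R\Gamma(\mathbb A^M,K)=K_0$.

**(T4) Orthogonality** [La], [BD, Appendices F, G]. Integrating $\mathcal L(aS)$ over $a\in\mathbb A^1$ with compact support gives $\delta_{S=0}[-2]$. Integrating $\mathcal L(aS)\otimes Rj_*\kappa(a)$ gives $j_!\kappa^{-1}(S)[-1]$, for any Kummer sheaf $\kappa$ on $\mathbb G_m$, including the trivial one.

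The Serre dual $\Gamma$ of $G$ is the perfection of an $m$-dimensional affine space. There is a universal bimultiplicative rank one local system $\mathcal E$ on $\Gamma\times G$. Integrating it over $\Gamma$ gives $\delta_1[-2m]$. An automorphism of $G$ over a perfect base induces an adjoint automorphism of $\Gamma$.

**(T5) Monodromy.** Let $2\le J\le5$ and $Q_b(t)=t^{J+1}+\sum_{0\le i<J}b_it^i$. The spaces $H^1_c(\mathbb A^1,\mathcal L(Q_b))=H^1(\mathbb A^1,\mathcal L(Q_b))$ form a lisse sheaf $\mathcal V$ of rank $J$ on $\mathbb A^J$. Its dual is obtained from $-Q_b$. Its geometric monodromy group contains $\mathrm{SL}_J$. Indeed, as $p\ge7$, this is [K1, Theorem 5.1] for polynomials of degree $J+1$, after translating and scaling $t$.

**(T6) Hooks.** A nonempty hook $\lambda$ is the representation $\mathrm{sgn}\otimes\bigwedge^{\lambda_1-1}\mathrm{std}$. So every constituent $\boxtimes_v\lambda^v$ of its restriction to a Young subgroup consists of hooks, with $\lambda^v_1\le\lambda_1$ and $\sum_v(\lambda_1^v-1)_+\le\lambda_1$.

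Let $\mathcal N$ be lisse of rank one on $\mathbb G_m$. Then $H^0_c=0$ and $\dim H^2_c\le1$. By Künneth and Pieri's rule,
$$H_c^i\bigl(X,\mathcal N^{\boxtimes n_1}\boxtimes(\mathcal N^\vee)^{\boxtimes n_2}\bigr)^{\lambda,\rho}=0\qquad(i>\nu+\lambda_1+\rho_1).\tag{2}$$
If $\mathcal N$ is nontrivial, only $i=\nu$ can occur.

**Lemma 4.** Let $f:Y'\to Y$ be a morphism of smooth varieties, and let $K\in{}^pD^{\ge\nu+\dim Y}(Y)$. If $f^*K\ge\nu+e$ outside a closed set of codimension at least $e$, then $f^*K\ge\nu+e$ everywhere.

*Proof.* Factor $f$ through its graph. By (T1), $f^*K\in{}^pD^{\ge\nu+\dim Y'}$. If $i$ is the inclusion of the closed set, then $i^!f^*K\ge\nu+e$. Now use the triangle $i_*i^!\to\mathrm{id}\to Rj_*j^*$. ∎

**Lemma 5.** Let $\mathbb G_m$ act on $\mathbb A^M$ with positive weights. Let $F$ be a complex on $\mathbb A^M$ defined over a finite field, and let $\widetilde F$ be its pullback under $(y,s)\mapsto s^{-1}\cdot y$. Then the natural map $R\Gamma(\mathbb A^M,F)\to(\Psi\widetilde F)_0$ is an isomorphism, where $\Psi$ is taken at $s=0$.

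*Proof.* The maps $(y,s)\mapsto(c\cdot y,cs)$ preserve $\widetilde F$. So each representation $H^i(\Psi\widetilde F)_0$ of $I$ is isomorphic to all its multiplicative translates. It is therefore tame [K2, 4.1.6], and it is quasi-unipotent by Grothendieck's theorem. For every Kummer sheaf $\kappa$ of finite order, (T3) gives
$$R\Gamma(I,(\Psi\widetilde F)_0\otimes\kappa)=R\Gamma(\mathbb A^M\times\mathbb G_m,\widetilde F\otimes\kappa)=R\Gamma(\mathbb A^M,F)\otimes R\Gamma(I,\kappa).$$
So the cone $K$ of our map has $R\Gamma(I,K\otimes\kappa)=0$ for all $\kappa$. A nonzero lowest cohomology group of $K$ would contain an eigenvector for tame inertia. Hence $K=0$. ∎

## 3. Local structure of the nearby cycles

Fix $l\ge0$ and $d\ge1$, and put $N=l+d$. Let $\gamma=n_1-n_2\in\mathbb F_p$. **We always take $l=0$ if $\gamma\ne0$.**

Let $B=B_{l,d}$ be the space of Laurent polynomials $P=\sum_{i=-l}^da_iz^i$. On $B\times X$ put
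$$P[x,y]=\sum_{i\ne0}a_iS_i=\sum P(x_a)-\sum P(y_b)-\gamma a_0,\qquad L=\mathcal L(P[x,y]).$$
For $p\nmid i_0$, let $B^{i_0}=\{a_{i_0}=1\}$. The map $(P,\tau)\mapsto P/\tau$ makes $B^{i_0}\times\mathbb A^1$ a chart of the projective completion $\overline B$, with boundary $\tau=0$. Extend $L$ from $X$ to $(\mathbb P^1)^\nu$ by $Rj_*$. Let $\Phi$ be its nearby cycles on $B^{i_0}\times(\mathbb P^1)^\nu$. Then $\Phi[\nu+N]$ is perverse.

### Factorization

Fix $\bar P\in B^{i_0}$, and choose a local parameter $t$ at each $v\in\mathbb P^1$. Put $r_0=l$, $r_\infty=d$, and $r_v=0$ otherwise. Put $\epsilon_v=1$ for $v\in\{0,\infty\}$ and $\epsilon_v=0$ otherwise. Let
$$J_v=\operatorname{ord}_v\bigl(t^{r_v+\epsilon_v}\,d\bar P/dt\bigr).$$
Then $\sum J_v[v]$ is the divisor of the nonzero section $z^{l+1}\bar P'$ of $\mathcal O(N)$. In particular $\sum J_v=N$.

**Lemma 6.** Let $(R,\mathfrak m)$ be the henselian local ring of $B^{i_0}$ at $\bar P$. For each $v$ there are $b_{v,i}\in\mathfrak m$ and a parameter $w_v\in t^{\epsilon_v}R\{t\}$, congruent to $t$ modulo $\mathfrak m$, such that the universal $P$ satisfies
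$$P=Q_v(w_v),\qquad Q_v(t)=\bar P(t)+t^{-r_v}\sum_{0\le i<J_v}b_{v,i}t^i .$$
Here $R\{t\}$ is the henselization of $R[t]$ at the origin, and $\bar P(t)$ is the expansion at $v$. The $b_{v,i}$ together form a coordinate system on $R$.

*Proof.* This is Tougeron's argument. Drop the index $v$, and put $H_b=t^{r+\epsilon}dQ/dt$. First solve
$$t^r\bigl(P(t+t^\epsilon\xi)-Q(t)\bigr)\equiv0\pmod{H_b^2}$$
for $b$ and a polynomial $\xi$ of degree less than $J$. By Weierstrass division these are $2J$ equations in $2J$ unknowns. Their linearization $(\xi,b)\mapsto\xi H_0-\sum b_it^i\bmod t^{2J}$ is bijective, so Hensel's lemma gives a solution in $\mathfrak m$.

The left side is now $H_b^2f$ with $f\in\mathfrak mR\{t\}$. Taylor's formula gives
$$t^r\bigl(Q(t+t^\epsilon H_b\eta)-Q(t)\bigr)=H_b^2\bigl(\eta+O(\eta^2)\bigr),$$
with regular coefficients. Hensel's lemma gives $\eta$ making this equal to $H_b^2f$. Combining the two substitutions gives $w_v$.

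The differential of $P\mapsto(b_{v,i})$ restricts the section $z^l\delta P$ to the divisor $\sum J_v[v]$. On the tangent space of $B$, this restriction map has kernel spanned by $z\bar P'$. That vector is not tangent to $B^{i_0}$, because $p\nmid i_0$. ∎

If $p\nmid l$ and $\bar a_{-l}=0$, then $a_{-l}$ is a unit multiple of $b_{0,0}$. If $p\nmid d$ and $\bar a_d=0$, then $a_d$ is a unit multiple of $b_{\infty,0}$.

Take a point $(\bar x,\bar y)\in(\mathbb P^1)^\nu$ with $\nu_v$ coordinates equal to $v$. The $b_{v,i}$, $w_v(x_a)$ and $w_v(y_b)$ are étale coordinates near $(\bar P,\bar x,\bar y)$. In them $P[x,y]=\sum_vW_v$, where
$$W_v=\sum_aQ_v(t_a)-\sum_bQ_v(t'_b)$$
is defined near the origin of $\mathbb A^{J_v}\times\mathbb A^{\nu_v}$. If $\gamma\neq0$, we subtract $\gamma Q_0(0)$ from $W_0$.

Let $\Phi_v$ be the nearby cycles of $\mathcal L(W_v/\tau)$. For $v\in\{0,\infty\}$ we first extend by $Rj_*$ across the hyperplanes $t_a=0$ and $t'_b=0$. By (T2),
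$$\Phi\cong\boxtimes_v\Phi_v\quad\text{near }(\bar P,\bar x,\bar y),\tag{3}$$
equivariantly for the stabilizer of $(\bar x,\bar y)$.

If $x_a\notin\{0,\infty\}$ and $P'(x_a)\ne0$, then $P(x_a)$ can be used as a coordinate, and $\Phi$ vanishes there by (T2). So on the support of $\Phi$, every coordinate is $0$, $\infty$ or a critical point of $P$. The same holds for $\Phi_v$. These supports are finite over the parameter spaces, so (T1) gives
$$\Phi\ge\nu,\qquad\Phi_v\ge\nu_v.\tag{4}$$
The same bounds hold for subquotients. Here and below, subquotients are taken in the appropriately shifted category of perverse sheaves.

### A filtration

On $\mathbb A^\nu$, let $\theta$ be the number of distinct nonzero values among the coordinates. Let $F^s\Phi$ be the smallest subobject whose quotient is supported on $\{\theta<s\}$. Equivalently, it is the image of ${}^pH^0j_!j^*\Phi\to\Phi$, where $j$ includes $\{\theta\ge s\}$.

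Locally $\theta=\sum\theta_v$, where $\theta_v$ counts the values near $v$, and we filter $\Phi_v$ in the same way. The description by images commutes with smooth pullback and exterior products, and it turns unions of open sets into sums. Hence
$$\operatorname{gr}^s\Phi\cong\bigoplus_{\sum s_v=s}\boxtimes_v\operatorname{gr}^{s_v}\Phi_v .\tag{5}$$
By the description of the support, only $s_v\le J_v$ occurs.

**Lemma 7.** Let $v\notin\{0,\infty\}$, $J=J_v\le5$ and $s\ge2$. If $\lambda,\rho$ are hooks and $H^{\nu_v}(\operatorname{gr}^s\Phi_v)_0^{\lambda,\rho}\ne0$, then $\lambda_1,\rho_1\ge s$.

*Proof.* Since $J+1<p$, we may choose $t$ so that $Q_v$ is the family $Q_b$ of (T5), up to an irrelevant constant. Put $a=|\lambda|$ and $a'=|\rho|$. The variable $b_0$ contributes the factor $\mathcal L((a-a')b_0/\tau)$, so $a\equiv a'\pmod p$. Let $\sigma$ be a nonzero isotypic germ, spread to an étale neighbourhood of the origin.

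*Reduction to $s=J$.* The pushforward of $\operatorname{gr}^s\Phi_v[\nu_v+J]$ to $\mathbb A^J$ is perverse. So its cohomology sheaf in degree $-J$ has no sections supported on a proper closed subset. Thus $\sigma$ is nonzero at a point above the generic $b$. That point assigns the coordinates to exactly $s$ of the $J$ critical points.

The closure of this point is parametrized by $b_0$ and the ordered critical points $z_1,\dots,z_J$, subject only to $\sum z_i=0$. The support of a section is closed. So $\sigma$ is nonzero at a nearby closed point where the $s$ occupied critical points coincide and differ from the others. That point is fixed by $\mathfrak S_a\times\mathfrak S_{a'}$.

Apply the normal form of Lemma 6 at this multiple critical point. The map to the new parameters is smooth, since $\delta Q\mapsto\delta Q\bmod(t-z_i)^s$ is surjective. So we may assume $s=J$.

*The case $s=J$.* Now $\operatorname{gr}^J\Phi_v=F^J\Phi_v$. By (4) for the quotient, $\sigma$ has nonzero image in $H^{\nu_v}(\Phi_v)_0$. The phase $W_v$ is weighted homogeneous of degree $J+1$. After extracting a $(J+1)$-st root of $\tau$, Lemma 5 identifies this group with
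$$H^0\bigl(\mathbb A^J,\mathcal V^{\otimes a}\otimes(\mathcal V^\vee)^{\otimes a'}\bigr).$$
As $\mathcal V$ lies in odd degree, the multiplicity space consists of the invariants of $\mathbb S_{\lambda'}\mathcal V\otimes\mathbb S_{\rho'}\mathcal V^\vee$. Here $\mathbb S$ denotes a Schur functor, and primes on partitions denote conjugates.

By (T5), $\lambda'=\rho'+(c,\dots,c)$ as $J$-tuples, with $Jc=a-a'$. So $p\mid c$. The second row of a hook is at most $1$, so $c=0$. Thus $\lambda=\rho$, and $\sigma$ is the identity of $\mathbb S_{\lambda'}\mathcal V$ tensored with a nonzero vector.

Choose $b$ in our neighbourhood so that $Q_b$ has $J$ distinct critical values. By (T2) and a dimension count, restriction to the Milnor fibres of the critical points gives
$$H^1(\mathbb A^1,\mathcal L(Q_b/\tau))=V_1\oplus\dots\oplus V_J .$$
Inertia acts on these lines by distinct characters. So the decomposition for $-Q_b$ is the dual one.

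The components of the tensor $\sigma$ in this decomposition are images of its germs at the points $(b,x,y)$. Those with $\theta<J$ vanish, because $F^J\Phi_v$ is zero near such a point. So $\sigma$ projects to zero on the tensors formed from $V'=V_1\oplus\dots\oplus V_{J-1}$ and its dual. That projection is given by the identity of $\mathbb S_{\lambda'}V'$. Hence $\mathbb S_{\lambda'}V'=0$, which means $\lambda_1\ge J$. ∎

## 4. Vanishing for power sums

Fix $m$ and $e$ as in Theorem 3. Put
$$W(l,d)=\{S_i=0\text{ for }-l\le i\le d,\ i\ne0\}\subset X.$$

**Proposition 8.** Let $(\lambda,\rho)$ be admissible, $d\ge m-2e$ and $p\nmid d$. Put $Y=W(l,d-1)\cap\{S_d=1\}$. Then $H^i_c(Y)^{\lambda,\rho}=0$ for $i>\nu-1-e$.

*Proof.* Let $A\subset B$ be spanned by the $z^i$ with $p\nmid i$. For a Kummer sheaf $\kappa$ of finite order, extended by zero to $\mathbb A^1$, put
$$K_{d,\kappa}=R\Gamma\bigl(A\times X,L\otimes\kappa(a_d)\bigr)^{\lambda,\rho}.$$
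By duality and (T4), $H^iK_{d,\kappa}$ is dual to
$$H_c^{2\nu+1-i}\bigl(W(l,d-1)\setminus W(l,d),\kappa(S_d)\bigr)^{\lambda,\rho}.$$
The cover of this variety obtained by extracting a $d$-th root of $S_d$ is $Y\times\mathbb G_m$. So it suffices to prove $K_{d,\kappa}\ge\nu+e$.

**Step 1: comparison of $A$ and $B$.** Write $B=A\times A'$, with $A'$ spanned by the other monomials. Since $S_{ip}=S_i^p$, the sheaf $L$ on $B$ is pulled back from $A$ under $a_i^\flat=\sum_{r\ge0}a_{ip^r}^{1/p^r}$. The map $(a,a')\mapsto(a^\flat,a')$ is an automorphism of the perfection of $B$.

In a boundary chart with $p\nmid i_0$, this automorphism changes the homogeneous coordinates by the terms $\tau^{1-1/p^r}a_{ip^r}^{1/p^r}$, $r\ge1$. So it and its inverse extend across $\tau=0$ as the identity. It preserves $a_d$, and it preserves $\tau$ when $i_0=d$.

Therefore boundary stalks over $A$ may be computed over $B$. Also, $\Phi$ on $B^d\times\mathbb A^\nu$ is the pullback of the corresponding complex on $U\times\mathbb A^\nu$, where $U=A\cap B^d$. We call the latter $\Phi$ too. It is perverse after the shift $[\nu+\dim U]$, and $\dim U\ge6N/7-1$.

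**Step 2: contraction.** Extend $L\otimes\kappa(a_d)$ by $Rj_*$ to a complex $\mathcal G$ on $\overline A\times\mathbb A^\nu$. It is equivariant, up to a Kummer sheaf, for $(a_i,x,y)\mapsto(c^{-i}a_i,cx,cy)$. Push forward along the proper variety $\overline A$ and apply (T3). This gives
$$K_{d,\kappa}=R\Gamma(\overline A\times\{0\},\mathcal G)^{\lambda,\rho}.$$

At boundary points with $\bar a_d=0$ the stalk is zero. Indeed, in the coordinates of Lemma 6, the complex has the exterior factor $\kappa(b_{\infty,0})$, extended by zero. The rest of the boundary is $U$.

On $A\times\mathbb A^\nu$, the function $\sum_{i>0}a_iS_i$ is regular and vanishes on $A\times\{0\}$. Put $d^*=d-\lfloor d/p\rfloor$. We obtain a triangle
$$\mathcal T\otimes R\Gamma_c(\mathbb A^{d^*-1}\times\mathbb G_m,\kappa)\to K_{d,\kappa}\to R\Gamma\bigl(I,R\Gamma_c(U\times\{0\},\Phi)^{\lambda,\rho}\otimes\kappa^{-1}\bigr).\tag{6}$$
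Here $\mathcal T$ is the contribution of the coefficients $a_i$ with $i<0$. It does not depend on $d$ or $\kappa$.

The triangle also holds for $d=1$ and trivial $\kappa$. Its third term is then $\ge\nu$, by (4). Its middle term is $\ge\nu-m-2$, by (2) and duality applied on $A$ and on $\{a_1=0\}$. Hence $\mathcal T\ge\nu-m-3$.

For our $d$, the first term of (6) is therefore $\ge\nu-m-4+2d^*\ge\nu+e$. It remains to prove
$$R\Gamma_c(U\times\{0\},\Phi)^{\lambda,\rho}\ge\nu+e.\tag{7}$$
Put $s_0=\dim U-e$. We treat $\Phi/F^{s_0}\Phi$ and $F^{s_0}\Phi$ separately.

**Step 3: the quotient.** Push $\Phi/F^{s_0}\Phi$ forward to $\mathbb A^\nu$ with compact support. Since $U$ is affine, the result lies in ${}^pD^{\ge\nu+\dim U}$. It is supported on $\{\theta<s_0\}$, which has dimension less than $s_0$. So its stalk at $0$ is $\ge\nu+e$.

**Step 4: the subobject.** It suffices to show $(F^{s_0}\Phi)^{\lambda,\rho}_{(\bar P,0)}\ge\nu+e$ for each $\bar P\in U$.

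Let $J\le N$ be the number $J_0$ attached to $\bar P$. We may assume $J\ge s_0$, since otherwise the stalk is zero. The lowest exponent of $\bar P$ is prime to $p$, so $\bar P=z^{J-l}f(z)$ with $f$ monic and $f(0)\ne0$.

Work over an étale neighbourhood of $\bar P$ in $B^d$. The support of $\Phi$ is finite over it and has an open and closed part whose fibre over $\bar P$ is just the origin. Let $K$ be the $(\lambda,\rho)$ part of the pushforward of $F^{s_0}\Phi$ from that part. Then $K[\nu+N]$ is perverse, and $K_{\bar P}$ is the stalk in question.

Put $r=\lfloor J/6\rfloor$. We apply Lemma 4, near $\eta=z^r$, to the map
$$\eta\longmapsto P_\eta=z^{J-l-6r}\,\eta(z)^6f(z)\in B^d,\qquad\eta\text{ monic of degree }r.$$
Call a root of $\eta$ *good* if it is simple and is not a root of $zf(z)$. At a good root $v$, the function $P_\eta$ has $J_v=5$. The locus where $c$ roots, counted with multiplicity, fail to be good has codimension at least $c/2$. So outside a closed set of codimension at least $e$, there are at least $r-2e$ good roots.

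For such $\eta$, apply (5) at the points above $P_\eta$ and use Frobenius reciprocity. The stalk $K_{P_\eta}$ is an iterated extension of complexes
$$\bigotimes_v(\operatorname{gr}^{s_v}\Phi_v)_0^{\lambda^v,\rho^v}.\tag{8}$$
Here $v$ runs over $0$ and the critical points specializing to $0$. So $\sum J_v=J$, $s_v\le J_v$ and $\sum s_v\ge s_0$.

By symmetry, suppose $\lambda_1\le m/2+1$. Each factor of (8) is $\ge\nu_v$. If the factor at a good root is nonzero in degree $\nu_v$, then
$$(5-s_v)+(\lambda^v_1-1)_+\ge4.$$
This is Lemma 7 if $s_v\ge2$, and it is trivial otherwise. By (T6), it can hold for at most $(J-s_0+\lambda_1)/4$ good roots. Each other good root raises the degree by at least one. So (8) is $\ge\nu+\Delta$, where
$$\Delta\ge\frac J6-1-2e-\frac{J-s_0+\lambda_1}4\ge\frac{11N}{84}-\frac{\lambda_1+9e+5}4 .$$
The last inequality uses $J\le N$ and $s_0\ge6N/7-1-e$.

Since $N\ge m-2e$ and $\lambda_1\le m/2+1$, we get $\Delta\ge e$ as soon as $m/42\ge15e+6$. This holds, because $15e+6\le21e\le21m/1000$. Lemma 4 gives $K_{\bar P}\ge\nu+e$, which proves (7). ∎

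**Corollary 9.** Let $(\lambda,\rho)$ and $d$ be as in Proposition 8. Consider two cases.

* (a) $\gamma\ne0$ and $l=0$. Put $L^\circ=L$.
* (b) $\gamma=0$ and $p\nmid l$. Let $L^\circ$ be the extension by zero of $L$ from $\{a_{-l}\ne0\}$.

Let $\Phi^\circ$ be formed from $L^\circ$ on the chart $B^d$. Then $(\Phi^\circ_{(z^d,0)})^{\lambda,\rho}\ge\nu+e-1$.

*Proof.* The variety $W(l',d-1)\setminus D$ is stratified by the finitely many nonempty sets $W(l',d'-1)\setminus W(l',d')$ with $d'\ge d$ and $p\nmid d'$. Each is fibred over $\mathbb G_m$ by $S_{d'}$. The fibres are as in Proposition 8, and $S_d$ is constant on them. So for every allowed $l'$,
$$H_c^i\bigl(W(l',d-1)\setminus D,\mathcal L(-S_d)\bigr)^{\lambda,\rho}=0\qquad(i>\nu+1-e).\tag{9}$$

Give $x,y$ weight $1$ and $a_i$ weight $d-i$, and put $\tau=s^d$. Lemma 5 identifies the stalk with $R\Gamma(B^d\times X,L^\circ)$. Now use duality and (T4).

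In case (a), $D$ is empty and $H^i$ is dual to $H_c^{2\nu-i}(W(0,d-1),\mathcal L(-S_d))$. So (9) gives the claim.

In case (b), $H^i$ is dual to
$$H_c^{2\nu+1-i}\bigl(W(l-1,d-1)\setminus W(l,d-1),\mathcal L(-S_d)\bigr).$$
By (9) for $l'=l-1$ and $l'=l$, its $(\lambda,\rho)$ part vanishes when $2\nu+1-i>\nu+2-e$. ∎

## 5. Proof of Theorem 3

In characteristic $p$, the equation $g=1$ is stronger than $S_1=\dots=S_m=0$. We impose both, which is redundant, and send only the variables dual to the $S_i$ to infinity.

Take $B=B_{l,m}$, with $l$ and $L^\circ$ as in case (a) or (b). On $\Gamma\times B\times X$, put
$$\mathcal K=\mathcal E(\chi,g(x,y))\otimes L^\circ.$$
We claim that
$$R\Gamma(\Gamma\times B\times X,\mathcal K)^{\lambda,\rho}\ge\nu+e-1.\tag{10}$$

This implies the theorem. In case (a), $H^i$ is dual to $H_c^{2\nu-i}(V)$ by (T4), and $D$ is empty. In case (b), it is dual to $H_c^{2\nu+1-i}$ of
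$$V\cap\{S_{-1}=\dots=S_{-l+1}=0,\ S_{-l}\ne0\}.$$
As $l$ runs over the positive integers prime to $p$, these sets stratify $V\setminus D$.

To prove (10), let $\pi$ be the projection to $\Gamma\times B$, and let $M=\dim(\Gamma\times B)$. Let $\mathcal H$ be the extension of $(R\pi_*\mathcal K)^{\lambda,\rho}$ to $\Gamma\times\overline B$ by $Rj_*$.

**Step 1: $\mathcal H\in{}^pD^{\ge\nu+M-2}$.** First use $L$ in place of $L^\circ$. On each fibre of $\pi$, the sheaf then has the form in (2), with $\mathcal N=\mathcal E(\chi,1-zu)\otimes\mathcal L(P(z))$.

For each $P$, at most one $\chi$ makes $\mathcal N$ trivial. Indeed, the map $\mathbb A^m\to G$ given by $(z_i)\mapsto\prod(1-z_iu)$ is finite, surjective and totally ramified over $1$. So it is surjective on fundamental groups.

Thus the compactly supported cohomology of the fibres lies in degree $\nu$ outside codimension $m$. Its $(\lambda,\rho)$ part lies in degrees at most $\nu+m+2$ everywhere. So that part of $R\pi_!$ of the dual sheaf lies in ${}^pD^{\le\nu+M+2}$, and duality gives the required bound for $R\pi_*$.

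The same argument applies on $\{a_{-l}=0\}$, with $M-1$ in place of $M$. The triangle $L^\circ\to L\to L|_{a_{-l}=0}$ then gives the bound in case (b). Finally, $Rj_*$ is left t-exact.

**Step 2: restriction to a linear space.** Let $Z$ be the linear subspace of the boundary of $\overline B$ spanned by the $z^i$ with $m-2e\le i\le m$ and $p\nmid i$. Then $\dim Z\ge e$.

A flag stratifies $\overline B\setminus Z$ by affine spaces $S$ of dimension at least $e+1$. By (T1), the restriction of $\mathcal H$ to $\Gamma\times S$ lies in ${}^pD^{\ge\nu-2+\dim\Gamma+\dim S}$. So does its compactly supported pushforward to $\Gamma$, which is therefore $\ge\nu+e-1$. Hence (10) follows once we show $\mathcal H|_{\Gamma\times Z}\ge\nu+e-1$.

**Step 3: stalks on $\Gamma\times Z$.** A point of $Z$ is represented by $\bar P=z^d+(\text{higher terms})$, with $d\ge m-2e$ and $p\nmid d$. Use the chart $a_d=1$. By (T2) and proper base change, the stalk of $\mathcal H$ at $(\bar\chi,\bar P)$ is obtained by applying $R\Gamma(I,-)$ to the $(\lambda,\rho)$ part of the cohomology of $(\mathbb P^1)^\nu$ with coefficients in the nearby cycles of $Rj_*\mathcal K$. As in §3, these nearby cycles have finite support in this fibre.

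We check that (3) survives the twist by $\mathcal E$, if $\Gamma$ is included in the factor at $\infty$. A finite coordinate $x_a$ contributes the sheaf $\mathcal E(\chi,1-x_au)$. This is lisse and independent of $\tau$, so it does not affect stalks. For a coordinate near $\infty$, put $t=1/x_a$ and $w=w_\infty$. Then
$$1-\frac ut=\Bigl(1-\frac{w(u)}{w(t)}\Bigr)\cdot\frac{w(t)\,(t-u)}{t\,(w(t)-w(u))}.$$
The last factor is a $G$-valued function regular at $t=0$, so it too contributes a lisse sheaf. The substitution $u\mapsto w(u)$ is an automorphism of $G$ over $R$, and we absorb it by the adjoint change of the coordinate $\chi$. The $y_b$ are treated in the same way. So (3) holds.

Every factor is $\ge\nu_v$, by the argument for (4). At $v=0$, choose $t$ with $\bar P=t^d$. Then $Q_0$ is the universal monic Laurent polynomial with exponents in $[-l,d]$.

Suppose $a$ of the $x$-coordinates and $a'$ of the $y$-coordinates lie at $0$. If $a-a'\ne\gamma$ in $\mathbb F_p$, the constant coefficient of $Q_0$ makes this factor zero, by (T2). Otherwise the factor is exactly the stalk in Corollary 9, with $(a,a')$ in place of $(n_1,n_2)$. The pairs $(\lambda^0,\rho^0)$ that occur are admissible by (T6). So this factor is $\ge\nu_0+e-1$, and the product is $\ge\nu+e-1$. This proves (10) and Theorem 3. ∎

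## 6. Betti numbers

From now on, $C$ denotes an absolute constant that may change from line to line, and $b_c$ denotes the total dimension of $H_c^*$. We measure complexity by generic linear sections, as in [SFFK]. Parametrizations of bounded degree are used for a similar purpose in [GWX].

Let $K$ be a complex on $\mathbb A^M$. Take a generic affine flag $\mathbb A^M=L_0\supset\dots\supset L_M\supset L_{M+1}=\emptyset$. Let $K_i$ be the extension of $K|_{L_i\setminus L_{i+1}}[-i]$ to $L_i$ by $Rj_*$. Put
$$c_i(K)=b_c(L_i,K_i),\qquad c(K)=\sum_ic_i(K).$$
Generic base change gives triangles $K|_{L_i}\to K_i[i]\to K|_{L_{i+1}}[-1]$. Hence
$$b_c(\mathbb A^M,K)\le c(K)\le2\sum_ib_c(L_i,K).\tag{11}$$

If $K$ is perverse, then so is $K_i$, and $H^*_c(L_i,K_i)$ lies in degree $0$. This is the dual of Artin vanishing combined with the affine weak Lefschetz theorem ([Be, Lemma 3.3], [K3, Appendix]). In that case $c_i(K)=|\chi_c(L_i\setminus L_{i+1},K)|$. It follows that $c$ is additive on perverse sheaves and that $c(K)=\sum_rc({}^pH^rK)$ in general. It is also subadditive in triangles.

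**Lemma 10.** Let $H$ be any affine hyperplane, and let a subscript denote restriction followed by extension by zero. Then $c(K_{\mathbb A^M\setminus H})\le2c(K)$ and $c(K_H)\le3c(K)$.

*Proof.* The second bound follows from the first, and we may assume $K$ is perverse. Choose the flag generic for $K_{\mathbb A^M\setminus H}$ as well. The triangles above show that $(K_{\mathbb A^M\setminus H})_i=(K_i)_{L_i\setminus H}$. So
$$c_i(K_{\mathbb A^M\setminus H})=\dim H^0_c(L_i\setminus H,K_i).$$

Let $H'$ vary in the smooth $M$-dimensional space of hyperplanes. By (T1), the complexes $R\Gamma_c(L_i\setminus H',K_i)$ are the stalks of an object of ${}^pD^{\ge M}$. Its cohomology sheaf in degree $0$ has no sections supported on a proper closed subset. So the stalk of that sheaf at $H$ has dimension at most the generic rank. For generic $H'$, excision bounds that rank by
$$\dim H^0_c(L_i,K_i)+\dim H_c^{-1}(L_i\cap H',K_i)=c_i(K)+c_{i+1}(K).$$
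Now sum over $i$. ∎

**Proposition 11.** If $\lambda,\rho$ are hooks, then $\dim H^*_c(V\setminus D)^{\lambda,\rho}\le C^{\nu+m}$.

*Proof.* Embed $\mathbb A^M$ by the monomials of degree at most $4$. Its generic linear sections are smooth complete intersections of quartics, transverse to infinity. The Chern class formula bounds their Euler characteristics by $C^M$. So the constant sheaf has $c\le C^M$. By Lemma 10, any variety in $\mathbb A^M$ defined by $r$ equations of degree at most $4$ satisfies
$$b_c\le C^{M+r}.\tag{12}$$

On the space of monic polynomials of degree $n_1$, let $\mathcal F_\lambda$ be the $\lambda$ part of the pushforward of the constant sheaf from the space of ordered roots. It is a shifted simple perverse sheaf with full support.

Consider triples $(f_1,f_2,\xi)$, where $f_1,f_2$ are monic of degrees $\lambda_1$ and $n_1-\lambda_1$, and
$$\xi^{\mathsf T}\operatorname{Bez}(f_2,f_2')\,\xi=1.$$
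We omit $\xi$ if $f_2=1$. The Bézout matrix has entries of degree at most $2$ and determinant $\pm\operatorname{disc}f_2$. As $p$ is odd, the cohomology of this family of quadrics generically contains the quadratic character of the discriminant.

Map the triples to $f=f_1f_2$. Generically, the compactly supported pushforward contains $\operatorname{Ind}(1\boxtimes\mathrm{sgn})$, and hence $\lambda$. Do the same for $\rho$, and let $\pi$ be the product map to $\mathbb A^\nu$. Then $(\mathcal F_\lambda\boxtimes\mathcal F_\rho)[\nu]$ is a perverse constituent of $R\pi_!\overline{\mathbb Q}_\ell$.

Embed $\mathbb A^\nu$ by the monomials of degree at most $2$. The nonempty preimages under $\pi$ of generic linear spaces are defined by $O(\nu)$ equations of degree at most $4$ in $O(\nu)$ variables. By (11) and (12), $c(\mathcal F_\lambda\boxtimes\mathcal F_\rho)\le C^\nu$.

In this embedding, the image of $V$ in the space of pairs $(f,g)$ is defined by at most $m$ linear equations and the condition $f(0)g(0)\ne0$. The image of $D$ is defined by $f'g=fg'$, which gives at most $\nu$ further linear equations. Lemma 10 and excision finish the proof. ∎

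## 7. Proof of Theorem 1 and Corollary 2

For monic $f$, let $\langle f\rangle=u^{\deg f}f(1/u)\in G(\mathbb F_q)$. For $\deg f=b+a$, put
$$\phi_{b,a}(f)=\sum_{d\mid f,\ \deg d=a}\mu(d).$$
Then $\Lambda_j=\sum_bb^j\phi_{b,n-b}$ on $\mathcal M_n$.

**Proposition 12.** Let $m\ge1000$, $a+b=a'+c=n$ and $b+c\le m$. Then
$$\sum_{\substack{f\ne g\in\mathcal M_n\\\langle f\rangle=\langle g\rangle}}\phi_{b,a}(f)\phi_{c,a'}(g)\ll C^nq^{n+3/2-m/2000}.$$

*Proof.* We may assume $m<n$, since otherwise the sum is empty.

Suppose first that $f/g$ is a $p$-th power. Write $f=df_1^p$ and $g=dg_1^p$, where $f_1\ne g_1$ have degree $r$. The condition $\langle f\rangle=\langle g\rangle$ forces $pr>m$. The number of such pairs is at most
$$\sum_{r>m/p}q^{n-(p-2)r}\ll q^{n-5m/7},$$
and each summand is at most $4^n$ in absolute value.

For the other pairs, write $f=T^if_0$ and $g=T^{i'}g_0$ with $f_0(0)g_0(0)\ne0$. Then $(f_0,g_0)$ runs over the $\mathbb F_q$-points of the image of $V\setminus D$, with $n_1=n-i$ and $n_2=n-i'$. The value $\phi_{b,a}(f)$ is a signed sum of at most two values $\phi_{b_0,a_0}(f_0)$ with $b_0\le b$.

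Up to sign, $\phi_{b_0,a_0}$ is the trace function of the sheaf attached to $\operatorname{Ind}_{\mathfrak S_{b_0}\times\mathfrak S_{a_0}}(1\boxtimes\mathrm{sgn})$. This representation is a sum of at most two hooks with first row at most $b_0+1$. So only admissible pairs occur.

The trace formula, Deligne's bound on weights [De], Theorem 3 and Proposition 11 bound each resulting sum by $C^nq^{(2n+2-e)/2}$. Now sum over $i$ and $i'$. ∎

### The diagonal

For $a+b=a'+c=n$, put
$$\Delta(b,a;c,a')=q^{-n}\sum_{f\in\mathcal M_n}\phi_{b,a}(f)\phi_{c,a'}(f).$$
Mark $b,c,a,a'$ by variables $x_1,x_2,y_1,y_2$. The generating series of $\Delta$ is an Euler product, whose factor at a prime of degree $r$ is
$$1+\frac{(x_1^r-y_1^r)(x_2^r-y_2^r)}{q^r-(x_1x_2)^r}.$$
The series therefore equals $E(x_1y_2,x_2y_1,y_1y_2)/(1-x_1x_2)$. Hence
$$\Delta(b,a;c,a')=\sum_{\substack{s+v=a',\ t+v=a\\ s\le b}}E_{s,t,v}.\tag{13}$$

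### Primitive characters

Take $m=N+1$. Let $\chi$ be a primitive character of $G(\mathbb F_q)$, that is, one nontrivial on $1+\mathbb F_qu^{N+1}$. Put
$$\ell_b=q^{-b/2}\sum_{f\in\mathcal M_b}\chi\langle f\rangle,\qquad \mu_a=q^{-a/2}\sum_{f\in\mathcal M_a}\mu(f)\chi\langle f\rangle .$$
By Weil's theorem, $\sum\ell_bz^b=\det(1-z\Theta_\chi)$ with $\Theta_\chi\in U(N)$, and $\sum\mu_az^a$ is its reciprocal. In particular,
$$\ell_b\overline{\ell_c}=\ell_{N-c}\overline{\ell_{N-b}}.\tag{14}$$

For $0\le b,c\le n$, let $I(b,c)$ be the average of $\ell_b\mu_{n-b}\overline{\ell_c\mu_{n-c}}$ over primitive $\chi$. We claim that
$$I(b,c)=\sum_{\substack{s,t,r\ge0,\ s+r=b,\ t+r=c\\ s+t+r\le\min(N,n)}}E_{s,t,n-s-t-r}+O\bigl(C^nq^{3/2-N/2000}\bigr).\tag{15}$$

For $N<1000$, both $I(b,c)$ and the sum are $O(C^n)$, so there is nothing to prove. If $b>N$ or $c>N$, both are zero. Otherwise there are two cases. In each we put $r=b-s=c-t$.

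If $b+c\le N$, apply orthogonality and Proposition 12 with $m=N+1$ and with $m=N$, and subtract. Up to the stated error, $I(b,c)=\Delta(b,n-b;c,n-c)$. The condition $s\le b$ in (13) says $r\ge0$. It implies $s+t+r\le b+c\le N$.

If $b+c>N$, first apply (14). The same argument, in degree $n+N-b-c\le n$, gives $I(b,c)=\Delta(N-c,n-b;N-b,n-c)$ up to the stated error. The condition $s\le N-c$ says $s+t+r\le N$. It implies $r>0$, because $b+c=s+t+2r$. This proves (15).

Put $\Sigma_j(\chi)=q^{-n/2}\sum_{f\in\mathcal M_n}\Lambda_j(f)\chi\langle f\rangle$. Multiply (15) by $b^jc^k$, sum over $b,c$, and set $d=s+t+r$. We obtain
$$\operatorname*{avg}_{\chi\text{ primitive}}\Sigma_j(\chi)\overline{\Sigma_k(\chi)}=\sum_{d=1}^{\min(N,n)}w_{j,k}(d,n-d)+O_{j,k}\bigl(C^nq^{3/2-N/2000}\bigr).\tag{16}$$

### Proof of Theorem 1

Take $m=n-h-1$. The short intervals are the fibres of $f\mapsto\langle f\rangle$. The mean of $\Lambda_j$ on $\mathcal M_n$ is $n^j-(n-1)^j$. So Parseval's identity gives
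$$\operatorname{Cov}_{j,k}(n,h)=q^{-m}\sum_{\chi\ne1}\Sigma_j(\chi)\overline{\Sigma_k(\chi)}.$$
For each $0\le N<m$, exactly $q^{N+1}-q^N$ of these characters come from primitive characters modulo $u^{N+2}$. Insert (16). The term $w_{j,k}(d,n-d)$ receives the weight
$$q^{-m}\sum_{N=d}^{m-1}(q^{N+1}-q^N)=1-q^{d-m}.$$
The errors sum to $O_{j,k}(C^nq^{3/2-(m-1)/2000})$, which is within the stated bound. ∎

### Proof of Corollary 2

The hypothesis on $q$ makes the error in Theorem 1 at most $O_{j,k}(q^22^{-n})$. Comparing Euler factors gives
$$E=\frac{(1-\alpha)(1-\beta)}{1-\gamma}\,\mathcal A,\qquad \mathcal A=\prod_P\Bigl(1-\frac{(\alpha^r-\gamma^r)(\beta^r-\gamma^r)}{(q^r-\alpha^r)(q^r-\beta^r)}\Bigr),\quad r=\deg P.$$
The product $\mathcal A$ is holomorphic and uniformly bounded for $|\alpha|,|\beta|,|\gamma|\le q^{1/3}$. Also $\mathcal A(1,1,\gamma)-1$ vanishes to second order at $\gamma=1$.

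Write $\mathcal A/(1-\gamma)=\sum A_{s,t,v}\alpha^s\beta^t\gamma^v$ and $A_v=\sum_{s,t}A_{s,t,v}$. Then
$$A_{s,t,v}\ll q^{-(s+t)/3},\qquad A_v=1+O(q^{-v/3}),\qquad\sum_{v\ge0}(A_v-1)=0.\tag{17}$$
Put $\delta_j(x)=x^j-(x-1)^j$. Extending the sum defining $w_{j,k}$ to all $s,t$ gives
$$w_{j,k}(d,v)=\sum_{s,t}A_{s,t,v}\,\delta_j(d-t)\,\delta_k(d-s)+O_{j,k}(2^{-d/2}).$$
Thus $w_{1,1}(d,v)=A_v+O(2^{-d/2})$. For $j+k\ge3$ we get
$$w_{j,k}(d,v)=jk\,A_v\,d^{j+k-2}+O_{j,k}(d^{j+k-3}).$$
Summing over $d$ proves the first assertion. The last assertion follows in the same way from (16), since $\Sigma_1(\chi)=-\operatorname{Tr}\Theta_\chi^n$.

For the second assertion, (13) and the prime polynomial theorem give
$$\sum_{d=1}^nw_{1,1}(d,n-d)=q^{-n}\sum_{f\in\mathcal M_n}\Lambda_1(f)^2=n+O(nq^{-n/2}).$$
With $m=n-h-1$, the main term of Theorem 1 is this quantity minus
$$\sum_{d=1}^n\min(1,q^{d-m})\,w_{1,1}(d,n-d)=\sum_{v\ge0}\min(1,q^{h+1-v})A_v+O(2^{-m/2}).$$
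By (17), the last sum is $h+2+\frac1{q-1}+O(q^{-h/3})$. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BD] M. Boyarchenko, V. Drinfeld, *A motivated introduction to character sheaves and the orbit method for unipotent groups in positive characteristic*, arXiv:math/0609769.

[Be] A. Beilinson, *On the derived category of perverse sheaves*, Lecture Notes in Math. 1289 (1987).

[Br] T. Braden, *Hyperbolic localization of intersection cohomology*, Transform. Groups 8 (2003).

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[ES] J. Ellenberg, M. Shusterman, *Averages of arithmetic functions over conductors of function fields*, arXiv:2601.01242.

[GM] D. Goldston, H. Montgomery, *Pair correlation of zeros and primes in short intervals*, Progr. Math. 70 (1987).

[GWX] H. Gou, V. Y. Wang, M. W. Xu, *Landau's problems through ratios of L-functions*, arXiv:2611.18825.

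[HM] D. Hast, V. Matei, *Higher moments of arithmetic functions in short intervals: a geometric perspective*, IMRN (2019).

[Il] L. Illusie, *Autour du théorème de monodromie locale*, Astérisque 223 (1994).

[K1] N. Katz, *Witt vectors and a question of Keating and Rudnick*, IMRN (2013).

[K2] N. Katz, *Gauss Sums, Kloosterman Sums, and Monodromy Groups*, Ann. of Math. Studies 116 (1988).

[K3] N. Katz, *Affine cohomological transforms, perversity, and monodromy*, J. Amer. Math. Soc. 6 (1993).

[KR] J. Keating, Z. Rudnick, *The variance of the number of prime polynomials in short intervals and in residue classes*, IMRN (2014).

[KS] M. Kapranov, V. Schechtman, *Shuffle algebras and perverse sheaves*, Pure Appl. Math. Q. 16 (2020).

[La] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

[Ma] Z. Y. Ma, *Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\mathbb F_q[t]$*, arXiv:2606.26440.

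[MS] H. Montgomery, K. Soundararajan, *Primes in short intervals*, Comm. Math. Phys. 252 (2004).

[R1] B. Rodgers, *The covariance of almost-primes in $\mathbb F_q[T]$*, arXiv:1311.4905.

[R2] B. Rodgers, *Arithmetic functions in short intervals and the symmetric group*, Algebra Number Theory 12 (2018).

[S] W. Sawin, *Square-root cancellation for sums of factorization functions over short intervals in function fields*, Duke Math. J. 170 (2021).

[SFFK] W. Sawin, A. Forey, J. Fresán, E. Kowalski, *Quantitative sheaf theory*, J. Amer. Math. Soc. 36 (2023).

[SS] W. Sawin, M. Shusterman, *On the Chowla and twin primes conjectures over $\mathbb F_q[T]$*, Ann. of Math. 196 (2022).
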